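\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\KL}{\mathcal{K}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\tr}{\operatorname{tr}}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill$\Box$\medskip}

\begin{document}

\title{Universality of spectral measures and tridiagonal models for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $k\times k$ matrix-valued spectral measure of an $n\times n$ Wigner matrix. It records all eigenvalues together with $k$ full rows of the eigenvector matrix, and it is equivalent to the band matrix produced by the block Lanczos algorithm. For entries with a regular density and $k\le n^{1/2-\varepsilon}$ we determine the law of this band matrix in total variation. Outside its first $k$ rows and columns it follows the Gaussian band model with independent entries, reweighted by an explicit function of three traces. The exponent $1/2$ is optimal if the third moment does not vanish. For $k=1$ this extends the tridiagonal model of the Gaussian ensembles to Wigner matrices, through all $n$ steps. In particular, any $o(n)$ of the recursion coefficients after the first pair are asymptotically independent and universal, with no moment matching beyond mean and variance.
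\end{abstract}

\section{Introduction}

A self-adjoint matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ and normalised eigenvectors $u_1,\dots,u_n$ has at the first unit vector the spectral measure
\begin{align*}
\mu_n=\sum_{\alpha=1}^n|u_\alpha(1)|^2\delta_{\lambda_\alpha}.
\end{align*}
The recursion coefficients of the polynomials orthogonal with respect to $\mu_n$ form a tridiagonal matrix, which is the output of the Lanczos or Householder algorithm. For the Gaussian ensembles its entries are independent normal and $\chi$ variables (Trotter (1984), Dumitriu and Edelman (2002)). Much of what is known about $\mu_n$ rests on this fact. Examples are the central limit theorem of Dette and Nagel (2012), the moderate deviations of Nagel (2013), and the large deviations and sum rules of Gamboa and Rouault (2011) and Gamboa et al.\ (2016). It is also the source of the operator limit of Ram\'irez et al.\ (2011).

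The independence comes from invariance under conjugation. A Wigner matrix with non-Gaussian entries has no such invariance, and a single Householder step makes its entries dependent. We ask whether the tridiagonal model nevertheless describes these matrices.

Several parts of this question have been answered. The fluctuations of $\int f\,d\mu_n$ for fixed $f$, and hence of finitely many recursion coefficients, were found by Pizzo et al.\ (2012) and O'Rourke et al.\ (2013). Finitely many eigenvector entries are asymptotically Gaussian by Knowles and Yin (2013) and Bourgade and Yau (2017); quantitative versions are due to Benigni and Lopatto (2026). For the universality of operator limits at the edge, see Krishnapur et al.\ (2016) and Kwak (2026). Closest to our question are two papers on sample covariance matrices. Paquette and Trogdon (2023) treat a fixed number of Lanczos steps. Ding and Trogdon (2021) reach $n^{a}$ steps with $a<1/6$, conjecture that their results hold for all $a<1$, and note that $a=1$ requires new tools.

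Our main result, Theorem \ref{main}, gives the joint law of all $n$ steps for Wigner matrices, in total variation. It also covers the block algorithm started from up to $n^{1/2-\varepsilon}$ unit vectors, and this range cannot be improved in general. We assume that the entries have a density with mild regularity. Some assumption of this kind is necessary, since for discrete entries the tridiagonal matrix has a discrete law. We make no claim about weaker forms of universality in that case.

The proof has three parts. First, a change of one matrix entry can be almost undone by a small rotation. This allows an exchange of entries, in the manner of Tao and Vu (2011), against arbitrary bounded invariant test functions. Repeating the exchange on dyadic scales, we create a Gaussian component of fixed size. (Matching many moments with a Gaussian divisible law is also used by Erd\H{o}s and Kolupaiev (2026).) Second, the Gaussian component quickly mixes eigenvectors with nearby eigenvalues, as in Bourgade and Yau (2017). We measure this mixing by entropy, using ideas from the local relaxation flow of Erd\H{o}s et al.\ (2011) and the two-scale method of Grunewald et al.\ (2009). Third, the variables which do not mix quickly are Gram matrices. We treat them column by column as Bubeck and Ganguly (2018) do, and we reach the sharp exponent with a second order Stein kernel (compare Fathi (2021)).

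Section 2 defines the matrices and states the results. Section 3 describes the band reduction and lists the known estimates that we use. All proofs are in Section 4.

\section{Wigner matrices, results}

Let $\mathbb F=\R$ for $\beta=1$ and $\mathbb F=\mathbb C$ for $\beta=2$, and let $\mathbb U_n$ be the orthogonal or unitary group. We give the self-adjoint $n\times n$ matrices over $\mathbb F$ the inner product $\langle X,X'\rangle=\frac\beta2\tr XX'$, with norm $|\cdot|$. Coordinates refer to the orthonormal basis formed by $\sqrt{2/\beta}\,E_{ii}$, $(E_{ij}+E_{ji})/\sqrt\beta$ and, if $\beta=2$, $\mathrm i(E_{ij}-E_{ji})/\sqrt2$, where $i<j$.

A \emph{Wigner matrix} $X$ has independent coordinates, with law $P$ off the diagonal and $P'$ on the diagonal. Both laws are centred, have all moments and do not depend on $n$. Their variances are $1$ and $s^2>0$. We put
\begin{align*}
m_3=\int x^3\,dP,\qquad \kappa=\int x^4\,dP-3 .
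\end{align*}
The Gaussian ensemble $G$ corresponds to $P=P'=\N(0,1)$.

Write $B(x,h)=[x-h,x+h]$. We call a law $P$ \emph{regular} if it has a density $p$ and there are constants $a\in(0,1]$, $\Lambda\ge2$ and $C,h_0>0$ such that
\begin{align}
\int|p(x+h)-p(x)|\,dx&\le C|h|^a &&(h\in\R),\label{R1}\\
P(B(x,\Lambda h))&\ge2P(B(x,h)) &&(x\in\R,\ 0<h\le h_0).\label{R2}
\end{align}
Affine images of normal, uniform, Beta and Gamma laws are regular. So is the convolution of any law with a regular one. From now on $P$ and $P'$ are regular.

\medskip

Let $1\le k<n$. If $\lambda_\alpha$ are the eigenvalues of $X/\sqrt n$ and $\tilde u_\alpha\in\mathbb F^k$ consists of the first $k$ entries of $u_\alpha$, the matrix-valued spectral measure is
\begin{align*}
\Sigma(X)=\sum_{\alpha=1}^n\tilde u_\alpha\tilde u_\alpha^*\,\delta_{\lambda_\alpha}.
\end{align*}
Almost surely there is a unique $Q\in\mathbb U_n$ fixing $e_1,\dots,e_k$ such that $T=Q^*XQ$ satisfies $T_{ij}=0$ for $|i-j|>k$ and $T_{j+k,j}>0$. We call $T=T(X)$ the \emph{band form} of $X$. It carries the same information as $\Sigma(X)$. By $T_j$ we denote the part of its $j$-th column on and below the diagonal.

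The entries of $T(G)$ on and below the diagonal are independent. Those with $|i-j|<k$ are distributed as $G_{ij}$, and
\begin{align}\label{band}
\beta\,T(G)_{j+k,j}^2\sim\chi^2_{\beta(n-k-j+1)}
\end{align}
(Dumitriu and Edelman (2002), Bloemendal and Vir\'ag (2016)).

The band form retains the upper left corner of $X$ and the lengths of the first $k$ columns, so these cannot be universal. We therefore keep them in the comparison model. With $N=n-k$ we write
\begin{align*}
X=\begin{pmatrix}X_{[k]}&V^*\\V&Z\end{pmatrix},\qquad
X^\sharp=\begin{pmatrix}X_{[k]}&V^{\sharp*}\\V^\sharp&Z\end{pmatrix},\qquad
X^G=\begin{pmatrix}X_{[k]}&V^{\sharp*}\\V^\sharp&Z^G\end{pmatrix}.
\end{align*}
Here $V^\sharp$ is obtained by multiplying each column $V_1,\dots,V_k$ of $V$ by its own independent Haar element of $\mathbb U_N$, and $Z^G$ is an independent Gaussian ensemble of size $N$. The columns $T_j(X^G)$ are independent, and for $j>k$ they are distributed as $T_j(G)$; see Section 3.

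Finally, define polynomials by $t_j(2\cos\vartheta)=2\cos j\vartheta$, and put
\begin{align*}
Y_j(Z)=\tr t_j(Z/\sqrt N)-\E\tr t_j(Z^G/\sqrt N).
\end{align*}
Let $\ell(y)=\ell(y_1,y_2,y_4)$ be the density of $\nu$ with respect to $\nu_0$, where
\begin{align*}
\nu&=\N\big(0,\tfrac{2s^2}\beta\big)\otimes\N\big(\tfrac{2(s^2-1)}\beta,\tfrac{4+2\kappa}\beta\big)\otimes\N\big(\tfrac\kappa\beta,\tfrac8\beta\big),\\
\nu_0&=\N\big(0,\tfrac2\beta\big)\otimes\N\big(0,\tfrac4\beta\big)\otimes\N\big(0,\tfrac8\beta\big).
\end{align*}
The lower right $N\times N$ block of $T(X^G)$ is conjugate to $Z^G$, so $Y(Z^G)$ is a function of $T(X^G)$.

\begin{thm}\label{main}
Let $\varepsilon>0$ and $1\le k=k_n\le n^{1/2-\varepsilon}$. Then
\begin{align*}
\lim_{K\to\infty}\limsup_{n\to\infty}\sup_{\mathcal E}
\Big|\mathbb P\big(T(X)\in\mathcal E\big)-\E\Big[\mathbf 1_{\{T(X^G)\in\mathcal E\}}\big(\ell(Y(Z^G))\wedge K\big)\Big]\Big|=0,
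\end{align*}
where the supremum is over all Borel sets. In particular, the laws of $T(X)$ and $T(X^G)$ are mutually contiguous. Their total variation distance converges to $\dtv(\nu,\nu_0)$, which is zero exactly when $\kappa=0$ and $s=1$.

If instead $m_3\ne0$, $k\le n/2$ and $k/\sqrt n\to\infty$, this distance converges to $1$.
\end{thm}

For $k=1$, $\kappa=0$ and $P'=\N(0,1)$, the local limit theorem for $|V_1|^2$ then gives $\dtv(T(X),T(G))\to0$. In this case every quantity computed from the tridiagonal form is universal, including the deflation times studied numerically by Pfrang et al.\ (2014). For general $\kappa$ and $s$, the weight $\ell$ is visible only to a positive fraction of the columns.

\begin{cor}\label{cor}
Let $k\le n^{1/2-\varepsilon}$, and let $J=J_n\subset\{k+1,\dots,n\}$ be deterministic with $|J|=o(n)$. Then
\begin{align*}
\dtv\big((T_j(X))_{j\in J},(T_j(G))_{j\in J}\big)\longrightarrow0 .
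\end{align*}
\end{cor}

For $k=1$, the recursion coefficients of $\mu_n$ are $a_j=T_{j+1,j}^2/n$ and $b_j=T_{jj}/n$. Wherever $J$ lies in $\{2,\dots,n\}$, those with $j\in J$ can thus be coupled to equal, with probability tending to one, independent variables with laws
\begin{align*}
\operatorname{Gamma}\big(\tfrac\beta2(n-j),\tfrac2{\beta n}\big)\qquad\text{and}\qquad\N\big(0,\tfrac2{\beta n}\big).
\end{align*}

The central step towards Theorem \ref{main} concerns the eigenvectors. Its meaning is that the columns of $V$, written in the eigenbasis of $Z$, point in independent uniform directions which are also independent of the spectrum (up to the phases of the eigenvectors).

\begin{thm}\label{rows}
For every $\varepsilon>0$, all large $n$ and all $k<n$,
\begin{align*}
\dtv\big(\Sigma(X),\Sigma(X^\sharp)\big)\le k\,n^{-1/2+\varepsilon}.
\end{align*}
If $m_3\neq0$ and $k\le n/2$, this distance is at least $\dtv(V^*V,V^{\sharp*}V^\sharp)\ge1-Cn/k^2$.
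\end{thm}

The law of $\Sigma(X^\sharp)$ depends on $Z$ only through its eigenvalues. The last ingredient compares these with the eigenvalues of $Z^G$.

\begin{lem}\label{eig}
Let $L_N$ be the density of the eigenvalues of $Z$ with respect to those of $Z^G$, regarded as a function of the matrix. Then
\begin{align*}
\lim_{K\to\infty}\limsup_{N\to\infty}\E\big|L_N(Z^G)-\ell(Y(Z^G))\wedge K\big|=0 .
\end{align*}
\end{lem}

\section{Band reduction, known estimates}

The columns of $Q$ are $q_j=e_j$ for $j\le k$, and $q_{j+k}$ is the normalised component of $Xq_j$ orthogonal to $q_1,\dots,q_{j+k-1}$. All inner products in this recursion are determined by the moments $\int x^l\,d\Sigma$, which are the upper left corners of $(X/\sqrt n)^l$. Hence $\Sigma(X)$ determines $T(X)$. Conversely $\Sigma(X)=\Sigma(T(X))$.

The group $\mathbb U_N$ acts isometrically on pairs by $\Omega\cdot(Z,V)=(\Omega Z\Omega^*,\Omega V)$. The derivative of this action in a skew-adjoint direction $A$ is
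\begin{align*}
A\cdot(Z,V)=([A,Z],AV).
\end{align*}
For fixed $X_{[k]}$, both $\Sigma(X)$ and $T(X)$ are invariant functions of $(Z,V)$.

Let $V=Q_1R$ be the QR decomposition. By the recursion, the first $k$ columns of $T(X)$ consist of $X_{[k]}$ and $R$. The lower right $N\times N$ block is the band form of $Z$ started from the frame $Q_1$. For $V^\sharp$ the frame is uniform and independent of $R$, and the columns of $R$ are independent. This gives the following fact.

\begin{itemize}
\item[($*$)] The lower right block of $T(X^\sharp)$ is independent of the first $k$ columns and is distributed as $T(\Omega Z\Omega^*)$, with $\Omega$ Haar distributed. The same holds for $X^G$, with $Z^G$ in place of $Z$.
\end{itemize}

We write $\|\cdot\|_2$ for the Euclidean or Hilbert--Schmidt norm. An event has \emph{high probability} if its complement has probability $O(N^{-D})$ for every $D$. The notation $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, means that $|\xi|\le N^\varepsilon\zeta$ with high probability for every $\varepsilon>0$. Whenever we take expectations of such bounds, the variables have moments of polynomial size.

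Call a pair $(Z,V)$ \emph{standard} if its coordinates are independent and centred, have uniformly bounded moments of each order, and have one common variance $\sigma^2$ off the diagonal and one on the diagonal, both bounded below. The following estimates are uniform over standard pairs. For a vector $x$ of such coordinates and deterministic $b$ and $B$, the usual moment inequalities give
\begin{align}\label{forms}
b^Tx\prec\|b\|_2,\qquad x^TBx-\E x^TBx\prec\|B\|_2 .
\end{align}
Let $\rho$ be the semicircle law on $[-2,2]$, with Stieltjes transform $m$ and $\alpha/N$-quantiles $\gamma_\alpha$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $W=Z/(\sigma\sqrt N)$. The local semicircle law and rigidity (Erd\H{o}s et al.\ (2013)) state that
\begin{align}
\max_{i,j}\big|(W-z)^{-1}_{ij}-\delta_{ij}m(z)\big|&\prec(N\operatorname{Im}z)^{-1/2},\label{local}\\
\lambda_\alpha-\gamma_\alpha&\prec N^{-2/3}\min(\alpha,N+1-\alpha)^{-1/3}.\label{rigid}
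\end{align}
The first bound holds simultaneously for $|\operatorname{Re}z|\le5$ and $N^{-1+\varepsilon}\le\operatorname{Im}z\le1$.

For $M\le N^{1/3}$, split $\{1,\dots,N\}$ into $M$ \emph{blocks} $I$ of consecutive indices whose sizes differ by at most one. Let $\Pi_I$ be the projection onto the eigenvectors of $Z$ with index in $I$. By \eqref{rigid}, with high probability the $\lambda_\alpha$ of each block lie in an interval of length $CM^{-2/3}$. On this event,
\begin{align}\label{comm}
|[A,Z]|\le C\sqrt N\,M^{-2/3}\|A\|_2\qquad\text{if $A$ commutes with all $\Pi_I$.}
\end{align}
If $Z$ has a density, we also have
\begin{align}\label{diag}
(\Pi_I)_{ii}-|I|/N\prec N^{-1/4}.
\end{align}
To see this, take $\operatorname{Im}z=N^{-1/2}$ in \eqref{local}. After convolution with the Cauchy kernel of that width, the spectral measure at $e_i$ and $\rho$ have densities differing by $O_\prec(N^{-1/4})$ on $[-5,5]$. The kernel has mass $O(N^{-1/4})$ outside $B(0,N^{-1/4})$, and $\rho$ has a bounded density. So the two measures agree on intervals up to $O_\prec(N^{-1/4})$, and \eqref{rigid} gives \eqref{diag}.

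We need two facts on linear statistics of Wigner matrices. By O'Rourke et al.\ (2013),
\begin{align}\label{mean}
\Big|\E\tr f(Z/\sqrt N)-N\int f\,d\rho\Big|\le C\|f\|_{C^7}
\end{align}
for $f\in C^7$ supported in $[-4,4]$, where $C$ depends only on bounds for the variances and fourth moments. By Bai and Yao (2005), any finitely many of the $Y_j(Z)$ converge jointly to independent normal variables. The limit of $(Y_1,Y_2,Y_4)$ is $\nu$, and that of every other $Y_j$ is $\N(0,2j/\beta)$. For $Z^G$ all moments converge as well.

Let $\KL$ denote relative entropy and $W_2$ the Wasserstein distance. We use the following inequalities.
\begin{itemize}
\item[(a)] Let $\omega\propto e^{-\Psi}dx$ on a convex open set, with $\nabla^2\Psi\ge c>0$. Then $cW_2^2(\pi,\omega)\le2\KL(\pi|\omega)\le c^{-1}\int\|\nabla\log\frac{d\pi}{d\omega}\|_2^2\,d\pi$ (Bobkov and Ledoux (2000)).
\item[(b)] The second inequality in (a) holds with $c=m/C$ for Haar measure on a product of groups $SO(m_I)$ or $SU(m_I)$ with all $m_I\ge m\ge3$, in the Hilbert--Schmidt metric (Anderson et al.\ (2010), Section 4.4).
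\item[(c)] Call a law \emph{simple} if it is a finitely supported law convolved with a non-degenerate centred normal law. Products of simple laws satisfy the Poincar\'e inequality. The constant is uniform if the atoms are bounded and the normal variances are bounded above and below (Bardet et al.\ (2018)).
\end{itemize}
Lastly, if $g$ is a standard Gaussian vector, Bessel's inequality for Hermite polynomials gives
\begin{align}\label{bessel}
\big\|\nabla_z^j\,\E\varphi(z+rg)\big\|_2^2\le j!\,r^{-2j}\,\E|\varphi(z+rg)|^2 .
\end{align}

\section{Proofs}

\begin{prop}\label{reduce}
There are simple laws $\tilde P,\tilde P'$ with the same first four moments as $P,P'$ and with the following property. If $(\tilde Z,\tilde V)$ has these coordinate laws, $0\le k\le\sqrt N$, and $\varphi$ is an invariant measurable function with $|\varphi|\le1$, then
\begin{align*}
|\E\varphi(Z,V)-\E\varphi(\tilde Z,\tilde V)|\le C/N .
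\end{align*}
\end{prop}

The proof uses two lemmas. The first produces a Gaussian component on any small scale. The second shows that an invariant function depends only weakly on a single coordinate. We abbreviate $\N_r=\N(0,r^2)$.

\begin{lem}\label{scale}
Let $P$ be regular with all moments, and let $K\ge2$ be an integer. For all small $r>0$ there is a probability measure $Q_r\le2P$ such that $P_r=Q_r*\N_r$ satisfies
\begin{align*}
\Big|\int F\,d(P-P_r)\Big|\le C_D\,r^{K+1}\sup_x\frac{|F^{(K+1)}(x)|}{(1+|x|)^D}
\end{align*}
for all $D\ge0$ and all smooth $F$ with bounded $F^{(K+1)}$. In particular $P_r$ and $P$ have the same first $K$ moments.
\end{lem}

\proof
Put $h=r/\eta$ with a small constant $\eta$, and $L=\Lambda^{2K+1}$. Assume $Lh\le h_0$. The sets
\begin{align*}
S_i(y)=B(y,\Lambda^{2i+1}h)\setminus B(y,\Lambda^{2i}h),\qquad0\le i\le K,
\end{align*}
lie in $B(y,Lh)$ and have mutual distance at least $h$. By \eqref{R2}, $P(S_i(y))\ge P(B(y,h))$. Sample $y$ from $P$, and then $x_i$ from $P$ conditioned on $S_i(y)$. The law of $x_i$ has a density with respect to $P$, which at $x$ is at most
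\begin{align*}
\int_{B(x,Lh)}\frac{P(dy)}{P(B(y,h))}\le2L+1,
\end{align*}
because each interval of length $h$ contributes at most $1$. With $c=((K+1)(2L+1))^{-1}$ there is therefore a function $g:\R\to[0,1]$ such that
\begin{align*}
P=\E\,\omega,\qquad\omega=g(y)\delta_y+c\sum_{i=0}^K\delta_{x_i}.
\end{align*}
Let $l_i$ be the Lagrange polynomials for the nodes $x_0,\dots,x_K$, and set
\begin{align*}
d_i=\int\big(e^{-r^2\partial^2/2}l_i-l_i\big)\,d\omega,\qquad\omega'=\omega+\sum_id_i\delta_{x_i}.
\end{align*}
On $B(y,Lh)$ we have $|l_i^{(j)}|\le Ch^{-j}$. Thus $|d_i|\le C\eta^2\le c$ for small $\eta$, and $0\le\omega'\le2\omega$. Every polynomial $q$ of degree at most $K$ equals $\sum_iq(x_i)l_i$, so $\int q\,d\omega'=\int e^{-r^2\partial^2/2}q\,d\omega$. Hence $\omega'*\N_r$ and $\omega$ have the same moments of order $0,\dots,K$. Put $Q_r=\E\,\omega'$. The estimate follows by expanding $F$ to order $K$ at $y$ and taking the expectation.
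\QED

\begin{lem}\label{deriv}
Let $z=(Z,V)$ be standard with $k\le\sqrt N$, and let $\varphi$ be invariant with $|\varphi|\le1$. For $0<r\le1$ put $\Phi(\cdot)=\E\varphi(\cdot+rg)$, with $g$ a standard Gaussian pair. Fix a basis vector $e$. Let $z^x$ be $z$ with its $e$-coordinate replaced by $x$, and let $F(x)=\E\Phi(z^x)$. Then, with $\delta=N^{-1/20}$,
\begin{align*}
r^j|F^{(j)}(x)|\le C_j\min\big(1,\ \delta^j(1+|x|)^{5j}\big),\qquad j\ge0 .
\end{align*}
\end{lem}

\proof
The bound $C_j$ follows from \eqref{bessel}, so we may assume $|x|\le N^{1/100}$. We claim that with high probability there is a skew-adjoint $A$ with
\begin{align}\label{undo}
|e+A\cdot z^x|\le\delta,\qquad\|A\|_2\le\delta^2 .
\end{align}
Given such an $A$, consider the curve $y(t)=\exp(tA)\cdot(z^x+te)$. Its $l$-th derivative at $0$ is obtained by applying $A\cdot$ exactly $l-1$ times to $A\cdot z^x+le$. Hence $|y^{(l)}(0)|\le C_l\delta^l$ for $l\ge1$. Since $\Phi$ is invariant, $\Phi(z^x+te)=\Phi(y(t))$. The chain rule and \eqref{bessel} give $|\partial_e^j\Phi(z^x)|\le C_j(\delta/r)^j$. On the exceptional event we use \eqref{bessel} alone. So the lemma follows from \eqref{undo}. In the rest of the proof we write $z^x=(Z,V)$.

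Suppose $e$ belongs to the $Z$-part. The replacement changes at most two entries of $W$, by $O_\prec(N^{-0.49})$. By \eqref{local} and the resolvent identity, the resolvent entries stay bounded at $\operatorname{Im}z=N^{-1+\varepsilon}$. All eigenvector entries are therefore $O_\prec(N^{-1/2})$, and in the eigenbasis $e_{\alpha\alpha'}\prec1/N$. Let $\zeta_\alpha$ be the eigenvalues of $Z$. Define, in the eigenbasis,
\begin{align*}
A_{\alpha\alpha'}=\frac{e_{\alpha\alpha'}}{\zeta_\alpha-\zeta_{\alpha'}}\quad\text{if }|\zeta_\alpha-\zeta_{\alpha'}|>N^{1/3},\qquad A_{\alpha\alpha'}=0\quad\text{otherwise}.
\end{align*}
Then $\|A\|_2\le CN^{-1/3}$, and $e+[A,Z]$ keeps only the entries of $e$ with $|\zeta_\alpha-\zeta_{\alpha'}|\le N^{1/3}$. By \eqref{rigid} and interlacing there are $O_\prec(N^{11/6})$ of these, so $|e+[A,Z]|\prec N^{-1/12}$. As $V$ is independent of $A$, \eqref{forms} gives $|AV|\prec\sqrt k\,\|A\|_2\le CN^{-1/12}$.

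Suppose $e$ belongs to the $V$-part. Let $w$ be its non-zero column and $v$ the corresponding column of $V$. Take $M=\lfloor N^{1/3}\rfloor$ blocks, and put $v_I=\Pi_Iv$ and $w_I=\Pi_Iw$. By \eqref{forms}, $\|v_I\|_2^2\ge cN^{2/3}$ with high probability, and $w_I^*v\prec N^{1/100}\|w_I\|_2$. Define
\begin{align*}
A=\sum_I\frac{v_Iw_I^*-w_Iv_I^*}{\|v_I\|_2^2},\qquad\text{so that}\qquad w+Av=\sum_I\frac{w_I^*v}{\|v_I\|_2^2}\,v_I .
\end{align*}
With high probability $\|A\|_2\le CN^{-1/3}$, and $|w+Av|\prec N^{1/100-1/3}$. The other columns of $V$ are independent of $A$ and contribute $O_\prec(N^{-1/12})$ as before. Finally \eqref{comm} gives $|[A,Z]|\le CN^{-1/18}$. This proves \eqref{undo} in both cases.
\QED

\noindent\textbf{Proof of Proposition \ref{reduce}:}\\
Take $K=100$, and fix $r_0$ with $2r_0^2<\min(1,s^2)$ such that Lemma \ref{scale} applies to $P$ and $P'$ for $r\le r_0$. We describe the steps for $P$; the same steps are carried out simultaneously for $P'$.

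Suppose we pass from the coordinate law $Q*\N_r$ to $\hat Q*\N_r$, where $Q$ and $\hat Q$ are centred, have variance $1-r^2$ and have bounded moments. We absorb the Gaussian parts into $\Phi$ and exchange the remaining coordinates one at a time. All intermediate pairs are standard. So $\E\varphi$ changes by a sum of $O(N^2)$ terms $\int F\,d(Q-\hat Q)$, with $F$ as in Lemma \ref{deriv}. Put
\begin{align*}
F_t=\sum_{j=0}^{K/2}\frac{(-t/2)^j}{j!}F^{(2j)} .
\end{align*}
The $t$-derivative of $F_t*\N(0,t)$ is a constant times $t^{K/2}F^{(K+2)}*\N(0,t)$. Integrating over $0\le t\le r^2$ and using Lemma \ref{deriv}, we get
\begin{align}\label{deconv}
\int F\,d(Q-\hat Q)=\int F_{r^2}\,d(Q*\N_r-\hat Q*\N_r)+O(\delta^{K+2}).
\end{align}
The same lemma gives $|F_{r^2}|\le C$ and $r^{K+1}|F_{r^2}^{(K+1)}(x)|\le C\delta^{K+1}(1+|x|)^C$. By Lemma \ref{scale},
\begin{align}\label{step}
\Big|\int F_{r^2}\,d(P-P_{r'})\Big|\le C\delta^{K+1}\le CN^{-5}\qquad\text{for }r'\in\{r,2r\},\ r'\le r_0 .
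\end{align}

Start with the largest $r=2^{-j}r_0$ such that $r^a\le N^{-5}$. Let $Q$ be the law of a variable with law $P$, rescaled so that its variance drops by $r^2$. The scaling factor is $1-O(r^2)$, so $\dtv(Q*\N_r,P*\N_r)\le Cr$. With \eqref{R1} this gives $\dtv(Q*\N_r,P)\le CN^{-5}$. Replacing $P$ by $Q*\N_r$ thus costs $O(N^{-3})$. By \eqref{deconv} and \eqref{step}, so does each of the $O(\log N)$ replacements
\begin{align*}
Q*\N_r\ \to\ P_r\ \to\ P_{2r}\ \to\ \cdots\ \to\ P_{r_0}.
\end{align*}
Here we use $P_{2r}=(Q_{2r}*\N_{\sqrt3r})*\N_r$ at every scale. Lastly, replace $Q_{r_0}$ by its Gauss quadrature measure with $K$ nodes, which has the same first $K$ moments. Taylor expansion of $F$ at $0$ shows that this costs $O(N^{-3})$ too. The resulting law is simple and shares its first $K$ moments with $P$.
\QED

If $P$ and $P'$ are simple, then $Z$ is the value at a fixed time $\tau>0$ of an Ornstein--Uhlenbeck process,
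\begin{align}\label{OU}
Z_t\overset d=e^{-t}Z_0+\sqrt{1-e^{-2t}}\,Z^G,\qquad0\le t\le\tau .
\end{align}
We choose $1-e^{-2\tau}$ to be half of the smaller of the two normal variances in $P$ and $P'$. Every $Z_t$ is then a Wigner matrix with simple laws, and the estimates of Section 3 hold uniformly in $t$.

\medskip

\noindent\textbf{Proof of Theorem \ref{rows}:}\\
For the upper bound we may assume $k\le N^{1/2-\varepsilon/2}$. After conditioning on $X_{[k]}$, we have to compare $\E\varphi(Z,V)$ with $\E\varphi(Z,V^\sharp)$ for invariant $\varphi$. The second expectation is also that of an invariant function of $(Z,V)$, obtained by averaging over the column rotations. By Proposition \ref{reduce} we may therefore assume that $P$ and $P'$ are simple.

Let $\Omega$ be Haar distributed and independent of everything else. Denote by $p_t$, $f_t$ and $q$ the densities of $\Omega\cdot(Z_t,V)$, $\Omega Z_t\Omega^*$ and $V^\sharp$. Then $\Omega\cdot(Z_t,V^\sharp)$ has density $f_t\otimes q$. Put
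\begin{align*}
h_t=\frac{p_t}{f_t\otimes q},\qquad H(t)=\KL(p_t|f_t\otimes q).
\end{align*}
By Pinsker's inequality it suffices to show $H(\tau)\prec k^2/N$.

Both $p_t$ and $f_t\otimes q$ solve the Fokker--Planck equation of \eqref{OU} in the variable $Z$. Hence
\begin{align}\label{diss}
H'(t)=-\int|\nabla_Z\log h_t|^2\,p_t .
\end{align}
The differentiation and integration by parts are justified because, for fixed $V$, both functions are mixtures of Gaussian densities with bounded means and a common covariance.

The conditional density of $V$ given $Z$ under $p_t$ is $\pi_Z=h_t(Z,\cdot)q$, and $H(t)=\int\KL(\pi_Z|q)f_t(Z)\,dZ$. Now $\pi_Z$ is a mixture of rotated copies of the law $P_V$ of $V$, and $q$ is rotation invariant. With $\gamma$ the standard Gaussian law, we get
\begin{align}\label{crude}
\KL(\pi_Z|q)\le\KL(P_V|q)=\KL(P_V|\gamma)-\KL(q|\gamma)\le CNk .
\end{align}
The equality holds because $q/\gamma$ depends only on the column lengths, which have the same law under $P_V$ and $q$.

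Take $M=\lceil\log^6N\rceil$ blocks and fix $Z$ satisfying \eqref{comm}. Let $\mathbb G$ be the product of the special orthogonal or special unitary groups of the ranges of the $\Pi_I$. Since $|I|>k$, the orbits of $\mathbb G$ are the level sets of the family of Gram matrices
\begin{align*}
\Gamma_Z(V)=(V^*\Pi_IV)_I .
\end{align*}
The function $h_t$ is invariant. For $A$ in the Lie algebra of $\mathbb G$, this and \eqref{comm} give
\begin{align*}
|\langle\nabla_V\log h_t,AV\rangle|=|\langle\nabla_Z\log h_t,[A,Z]\rangle|\le C\sqrt N\,M^{-2/3}\|A\|_2\,|\nabla_Z\log h_t| .
\end{align*}
Apply (b) to $R\mapsto h_t(Z,RV)$ on $\mathbb G$, with $m=\lfloor N/M\rfloor$, and integrate against $q$. The average of $h_t(Z,\cdot)$ over $\mathbb G$ is the density of the image measure $\Gamma_Z\pi_Z$ with respect to $\Gamma_Zq$. So we obtain
\begin{align*}
\KL(\pi_Z|q)-\KL(\Gamma_Z\pi_Z|\Gamma_Zq)\le CM^{-1/3}\int|\nabla_Z\log h_t|^2\,d\pi_Z .
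\end{align*}
We integrate over $Z$, using \eqref{crude} where \eqref{comm} fails. By \eqref{diss},
\begin{align*}
H(t)\le-CM^{-1/3}H'(t)+\mathcal R(t)+1/N,\qquad\mathcal R(t)=\int\KL(\Gamma_Z\pi_Z|\Gamma_Zq)f_t(Z)\,dZ .
\end{align*}
Since $\Gamma_{\Omega Z\Omega^*}(\Omega V)=\Gamma_Z(V)$, convexity gives $\mathcal R(t)\le\E\,\KL(\Gamma_{Z_t}P_V|\Gamma_{Z_t}q)$. By Lemma \ref{gram} below, this is $O_\prec(k^2/N)$ uniformly in $t$. Gronwall's inequality and \eqref{crude} yield
\begin{align*}
H(\tau)\le CNk\,e^{-c\tau\log^2N}+\sup_t\mathcal R(t)+1/N\prec k^2/N .
\end{align*}

For the lower bound we return to the original laws and assume $k\ge2$. The matrix $V^*V=n\int x^2d\Sigma-n(\int x\,d\Sigma)^2$ is a function of $\Sigma$. Identify the columns of $V$ with their coordinate vectors in $\R^{\beta N}$ and consider
\begin{align*}
S=(\beta N)^{-3/2}\sum_{b<b'}\langle V_b,V_{b'}\rangle^3,
\end{align*}
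a function of $V^*V$. For both $V$ and $V^\sharp$ the normalised summands have bounded variance. For $V^\sharp$ they are centred and uncorrelated, because the sign of any one column can be flipped. For $V$ each has mean $m_3^2/\sqrt{\beta N}$. Two summands with one common column $x$ have covariance $\operatorname{Var}(m_3(\beta N)^{-3/2}\sum_ix_i^3)=O(N^{-2})$, and summands with no common column are independent. So both variances of $S$ are $O(k^2)$, while the means differ by at least $ck^2/\sqrt N$. Chebyshev's inequality completes the proof.
\QED

\noindent\textbf{Proof of Lemma \ref{eig}:}\\
By Proposition \ref{reduce} with $k=0$, we may assume that $P$ and $P'$ are simple. Let $\pi_t$ and $\pi_\infty$ be the laws of the ordered eigenvalues of $Z_t/\sqrt N$ and $Z^G/\sqrt N$. Thus $\pi_\infty\propto e^{-\Psi}d\lambda$ with
\begin{align*}
\Psi(\lambda)=\frac{\beta N}4\sum_\alpha\lambda_\alpha^2-\beta\sum_{\alpha<\alpha'}\log(\lambda_{\alpha'}-\lambda_\alpha).
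\end{align*}
In this proof let
\begin{align*}
H(t)=\KL(\pi_t|\pi_\infty),\qquad\mathcal I(t)=\frac2{\beta N}\int\Big\|\nabla\log\frac{d\pi_t}{d\pi_\infty}\Big\|_2^2\,d\pi_t .
\end{align*}
These are the entropy and the Fisher information of $\Omega Z_t\Omega^*$ relative to $Z^G$. Hence $H'=-\mathcal I$, the function $\mathcal I$ is non-increasing, and $H(0)\le CN^2$. We first show that for every integer $1\le M\le\log^4N$,
\begin{align}\label{defect}
H(t)\le CM^{-1/2}\,\mathcal I(t)+C_0M^{15}.
\end{align}

Split $[-2,2]$ into $M$ intervals $J_l$ of equal length and put $B_l=\{\alpha:\gamma_\alpha\in J_l\}$. Choose smooth functions $0\le g_l\le1$ supported in $J_l$, equal to $1$ on its middle third, with $|g_l^{(j)}|\le C_jM^j$. Then $|B_l|\ge cNM^{-3/2}$ and $\sum_\alpha g_l(\gamma_\alpha)\ge c|B_l|$. Define
\begin{align*}
S_l(\lambda)=\sum_\alpha g_l(\gamma_\alpha)(\lambda_\alpha-\gamma_\alpha).
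\end{align*}
Let $f$ be $\int_{-\infty}^xg_l$ multiplied by a fixed smooth cutoff which equals $1$ on $[-3,3]$ and vanishes outside $[-4,4]$. By Taylor's formula and \eqref{rigid}, $S_l=\sum_\alpha(f(\lambda_\alpha)-f(\gamma_\alpha))+O_\prec(1/N)$. Moreover $\sum_\alpha f(\gamma_\alpha)=N\int f\,d\rho+O(1)$, and $\sum_\alpha f(\lambda_\alpha)$ has bounded variance by (c). With \eqref{mean} we get $\E S_l^2\le CM^{12}$, under $\pi_t$ and under $\pi_\infty$.

Let $w\ge0$ be a $C^2$ function vanishing on $[-5,5]$, with $0\le w''\le1$ and $w''=1$ outside $[-6,6]$. Put $U=U_1+U_2$, where
\begin{align*}
U_1=\sum_l\ \sum_{\alpha<\alpha'\text{ in }B_l}w\big(M(\lambda_\alpha-\lambda_{\alpha'})\big),\qquad U_2=N\sqrt M\sum_l\frac{S_l^2}{|B_l|}.
\end{align*}
In the Hessian of $\Psi+U_1$ in a direction $v$, each pair in $B_l$ contributes at least $M^2(v_\alpha-v_{\alpha'})^2/36$. Let $\bar v_l$ be the mean of $v$ over $B_l$. As $M^2|B_l|\ge cN\sqrt M$, the Hessian of $\Psi+U$ is at least
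\begin{align*}
cN\sqrt M\sum_l\Big[\sum_{\alpha\in B_l}(v_\alpha-\bar v_l)^2+\frac1{|B_l|}\Big(\sum_\alpha g_l(\gamma_\alpha)v_\alpha\Big)^2\Big]\ge c'N\sqrt M\,\|v\|_2^2 .
\end{align*}
For the last step, the Cauchy--Schwarz inequality and $\sum_\alpha g_l(\gamma_\alpha)\ge c|B_l|$ show that the bracket also controls $|B_l|\bar v_l^2$.

Let $\omega\propto e^{-U}\pi_\infty$. By $U\ge0$, Jensen's inequality and (a),
\begin{align*}
H(t)&\le\KL(\pi_t|\omega)+\int U\,d\pi_\infty\\
&\le\frac{C\,\mathcal I(t)}{\sqrt M}+\frac C{N\sqrt M}\int\|\nabla U\|_2^2\,d\pi_t+\int U\,d\pi_\infty .
\end{align*}
By \eqref{rigid}, $U_1$ and $\nabla U_1$ vanish with high probability and contribute $o(1)$. Further, $\|\nabla U_2\|_2^2\le4N\sqrt M\,U_2$, and $\E U_2\le CM^{15}$ under both laws. This proves \eqref{defect}.

Thus $H'\le-c\sqrt M(H-C_0M^{15})$. The choice $M_0=\lfloor\log^4N\rfloor$ gives $H(\tau/3)\le2C_0M_0^{15}$ for large $N$. After that time, as long as $H\ge2C_0$, the choice $M=\lfloor(H/2C_0)^{1/15}\rfloor$ gives $H'\le-cH^{31/30}$. Hence $H(2\tau/3)\le C$, and $\mathcal I(\tau)\le3H(2\tau/3)/\tau\le C$.

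It remains to identify $L_N$. Below, $L_N$ and $Y$ are evaluated at $Z^G$. We have $\E|\nabla\sqrt{L_N}|^2=\mathcal I(\tau)/4\le C$. Fix $D\ge4$. The Hermite projection of $\sqrt{L_N}$ onto polynomials of degree at most $D$ is then within $C/\sqrt D$ of $\sqrt{L_N}$ in $L^2$. This projection is invariant under conjugation, so it equals $q_N(Y_1,\dots,Y_D)$ for a polynomial $q_N$ of degree at most $D$. We have $\E q_N(Y)^2\le1$, and the moments of $Y$ converge to those of a non-degenerate Gaussian vector $Y^\infty$. So the coefficients of $q_N$ are bounded. Every subsequence has a further one along which $q_N\to q_\infty$, and then
\begin{align*}
\limsup\E|L_N-q_\infty(Y)^2|\le C/\sqrt D .
\end{align*}
For bounded continuous $\psi$, the central limit theorem of Section 3 gives $\E[\psi(Y)L_N]\to\E[\psi(Y^\infty)\ell(Y^\infty)]$. It follows that $\E|\ell(Y^\infty)-q_\infty(Y^\infty)^2|\le C/\sqrt D$. Combining the two bounds,
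\begin{align*}
\limsup_{N\to\infty}\E|L_N-\ell(Y)\wedge K|\le2C/\sqrt D+\E(\ell(Y^\infty)-K)_+ .
\end{align*}
Now let $D\to\infty$ and $K\to\infty$.
\QED

\noindent\textbf{Proof of Theorem \ref{main}:}\\
By Theorem \ref{rows}, applied with $\varepsilon/2$, we may replace $T(X)$ by $T(X^\sharp)$. The law of $\Omega Z\Omega^*$ has density $L_N$ with respect to that of $Z^G$. By ($*$), the law of $T(X^\sharp)$ therefore has density $L_N(Z^G)$ with respect to that of $T(X^G)$. Lemma \ref{eig} gives the first assertion. Contiguity and the limit of the distance follow, because $\ell$ is positive and continuous, $(Y_1,Y_2,Y_4)(Z^G)$ converges in law to $\nu_0$, and $\int\ell\,d\nu_0=1$. The last assertion follows from the lower bound in Theorem \ref{rows}, since $X^G$ and $X^\sharp$ share the block $V^\sharp$.
\QED

\noindent\textbf{Proof of Corollary \ref{cor}:}\\
Let $T'$ be the lower right block of $T(X^G)$, and $Y=(Y_1,Y_2,Y_4)(T')$. Let $\hat Y$ be the same vector after the columns $T_j$, $j\in J$, have been resampled. By \eqref{band} the entries are Lipschitz images of independent Gaussian vectors, so they satisfy a uniform Poincar\'e inequality. The gradient of $Y_l$ in one column has length at most $CN^{-1/2}$ times the operator norm of $t_l'(T'/\sqrt N)$. Hence $\E\|Y-\hat Y\|_2^2\le C|J|/N\to0$. In Theorem \ref{main} we may thus replace $Y$ by $\hat Y$, which is independent of $(T_j(X^G))_{j\in J}$. Since $\E[\ell(\hat Y)\wedge K]\to1$ as $n\to\infty$ and then $K\to\infty$, the claim follows.
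\QED

It remains to prove the estimate on Gram matrices which was used for Theorem \ref{rows}. This is where the exponent $1/2$ arises.

\begin{lem}\label{gram}
Let $P,P'$ be simple, $1\le k\le N^{1/2-\varepsilon}$ and $M=\lceil\log^6N\rceil$. Let $P_V$ and $q$ be the laws of $V$ and $V^\sharp$. Then, uniformly in $0\le t\le\tau$,
\begin{align*}
\E\,\KL(\Gamma_{Z_t}P_V\,|\,\Gamma_{Z_t}q)\prec k^2/N .
\end{align*}
\end{lem}

\proof
We identify $\mathbb F^N$ with $\R^{\beta N}$ through the coordinates. Then $\Pi_I$ is a real projection of rank $m_I=\beta|I|$. Let $D_I\in\R^{\beta N}$ be its diagonal. Powers of $M$ are absorbed in the notation $\prec$.

\smallskip
\emph{Step 1: reduction to one column.} We reveal the Gram matrices column by column. Under $q$, the law of the entries added by column $b$, given the earlier columns, depends only on the earlier Gram entries. By the chain rule and convexity, it suffices to bound the expected relative entropy of these new entries, given $Z_t$ and $V_1,\dots,V_{b-1}$, by $O_\prec(k/N)$.

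Let $\Pi_I^0$ be the projection onto the $\mathbb F$-span of $\Pi_IV_1,\dots,\Pi_IV_{b-1}$, and $\Pi_I'=\Pi_I-\Pi_I^0$. Apply the Gram--Schmidt procedure in each block, and add the multiples by $\mathrm i$ if $\beta=2$. Let $\Theta$ be the real matrix with these $d=\beta M(b-1)$ orthonormal rows, and let $\theta_i\in\R^d$ be its columns. The new Gram entries are a function of $\chi(V_b)$, where
\begin{align*}
\chi(v)=\big(\Theta v,\ (|\Pi_I'v|)_I\big)\in\R^{d+M}.
\end{align*}
Write $V_b=x+rg$, with $r>0$ fixed and so small that the coordinates of $x$ still have a simple law, of variance $\sigma^2=1-r^2$. Here and below $g$ is an independent standard Gaussian vector of the appropriate dimension. The law of $\chi(x+rg)$ is obtained from that of $\chi(x)+rg$ by a fixed Markov kernel: square each of the last $M$ coordinates, add $r^2$ times an independent chi-square variable, and take the root. The same kernel works for $\Omega x$, with $\Omega$ Haar distributed. Put $r_1=r/\sqrt2$. By joint convexity, the entropy in question is at most
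\begin{align*}
\KL\big(\chi(x)+rg\,\big|\,\chi(\Omega x)+rg\big)\le r^{-2}\,W_2^2\big(\chi(x)+r_1g,\ \chi(\Omega x)+r_1g\big).
\end{align*}
We shall find a deterministic Gaussian law $\mathcal G$, depending only on $N$, $b$, $r$ and the law of $x$, such that
\begin{align}\label{goal}
W_2^2\big(\chi(x)+r_1g,\ \mathcal G\big)\prec k/N .
\end{align}
The left side is a function of the random data $(\Pi_I,\Theta)$ and is always $O(N)$. The proof applies equally when these data are built from a Gaussian ensemble and Gaussian earlier columns. In that case they are distributed as $(\Omega^*\Pi_I\Omega,\Theta\Omega)$. By convexity of $W_2^2$, the bound \eqref{goal} then also holds for $\chi(\Omega x)$. So the lemma follows from \eqref{goal} and the triangle inequality.

\smallskip
\emph{Step 2: properties of the data.} We claim that
\begin{align}\label{generic}
\max_i|\theta_i|^2\prec\frac kN,\qquad|\Theta D_I|^2\prec k,\qquad\Big\|\sum_i\theta_i^{\otimes3}\Big\|_2^2\prec\frac kN .
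\end{align}
Let $\hat\Theta$ have the rows $\Pi_IV_{b'}/\sqrt{m_I}$ with $b'<b$, together with their multiples by $\mathrm i$ if $\beta=2$. By \eqref{forms}, $\|\hat\Theta\hat\Theta^T-\mathrm{Id}\|_2\prec k/\sqrt N\le N^{-\varepsilon}$. So with high probability $\Theta=B\hat\Theta$ for a matrix $B$ of operator norm at most $2$, and it suffices to prove \eqref{generic} for $\hat\Theta$.

By \eqref{forms}, the entries of $\hat\Theta$ are $O_\prec(N^{-1/2})$ and those of $\hat\Theta D_I$ are $O_\prec(1)$. This gives the first two bounds. An entry of the tensor involves three columns of $V$. If they coincide, the entry is $O_\prec(N^{-1/2})$. Otherwise one column occurs exactly once. The entry is then a linear form in that column, whose coefficient vector is independent of it and has length $O_\prec(1/N)$. The squared norm of the tensor is therefore $O_\prec(k/N+k^3/N^2)=O_\prec(k/N)$.

From now on the data are fixed and satisfy \eqref{diag} and \eqref{generic}. Expectations refer to $x$ and $g$.

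\smallskip
\emph{Step 3: linearisation.} Put
\begin{align*}
F=\big(\Theta x,(F_I)_I\big),\qquad F_I=\frac{|\Pi_Ix|^2-\sigma^2m_I}{2\sigma\sqrt{m_I}} .
\end{align*}
By \eqref{forms}, $F_I\prec1$ and $|\Pi_I^0x|^2-\sigma^2\beta(b-1)\prec\sqrt k$. Hence
\begin{align*}
|\Pi_I'x|=\sigma\sqrt{m_I-\beta(b-1)}+F_I+O_\prec(\sqrt{k/N}).
\end{align*}
So up to a deterministic shift we may replace $\chi(x)$ by $F$ in \eqref{goal}.

Let $\mathcal C$ be the covariance of $F$, and let $c_3,c_4$ be the third and fourth cumulants of $x_1$. Then $\operatorname{Cov}(\Theta x)=\sigma^2\mathrm{Id}$ and
\begin{align*}
\operatorname{Cov}(\Theta x,F_I)=\frac{c_3\,\Theta D_I}{2\sigma\sqrt{m_I}},\qquad
\operatorname{Cov}(F_I,F_{I'})=\frac{2\sigma^4m_I\delta_{II'}+c_4\langle D_I,D_{I'}\rangle}{4\sigma^2\sqrt{m_Im_{I'}}} .
\end{align*}
The deviations in \eqref{diag} sum to zero over $i$, so $\langle D_I,D_{I'}\rangle=m_Im_{I'}/(\beta N)+O_\prec(\sqrt N)$. Thus $\|\mathcal C-\mathcal C_*\|_2^2\prec k/N$ for a matrix $\mathcal C_*$ which does not depend on the data. It is positive semidefinite because $c_4\ge-2\sigma^4$. The matrix square root is Lipschitz for $\|\cdot\|_2$ on matrices bounded below by $r_1^2$. Writing $\mathcal C_1=\mathcal C+r_1^2\mathrm{Id}$, it is therefore enough to show
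\begin{align}\label{goal2}
W_2^2\big(F+r_1g,\ \N(0,\mathcal C_1)\big)\prec k/N .
\end{align}

\smallskip
\emph{Step 4: two integrations by parts.} Let $p$ be the density of $x_1$. For smooth $f$ of polynomial growth define $\mathcal Tf(y)=p(y)^{-1}\int_y^\infty(f-\E f(x_1))\,p$, so that
\begin{align*}
\operatorname{Cov}(f(x_1),\psi(x_1))=\E[\mathcal Tf(x_1)\psi'(x_1)].
\end{align*}
Since the law is simple, $(\log p)'(y)=-cy+O(1)$. Hence $\mathcal Tf$ and its derivative have polynomial growth. Put $\xi_1=\mathcal T(y)$, $\xi_2=\mathcal T(y^2)$ and $\xi_3=\mathcal T\xi_1$, and note that $\E\xi_1(x_1)=\sigma^2$.

For each component $F_l$ of $F$ we have $\E[F_l\psi(x)]=\E\langle w_l,\nabla\psi\rangle$. For the linear components the vector field is $w_l(i)=\Theta_{li}\xi_1(x_i)$, and for $F_I$ it is
\begin{align*}
w_I(i)=\frac1{2\sigma\sqrt{m_I}}\Big((\Pi_I)_{ii}\,\xi_2(x_i)+\xi_1(x_i)\sum_{j\ne i}(\Pi_I)_{ij}x_j\Big).
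\end{align*}
The matrix $(\langle w_l,\nabla F_{l'}\rangle)_{l,l'}$ has expectation $\mathcal C$. Write it as $\mathcal C+\Delta_0+\Delta_1$, where
\begin{align*}
\Delta_0=\sum_i(\xi_1(x_i)-\sigma^2)\,\theta_i\theta_i^T
\end{align*}
is the fluctuation of its linear block. The entries of $\Delta_1$ are the centred versions of $\Theta w_I$, $\Theta\tilde w_I$ and $\langle w_I,\nabla F_{I'}\rangle$, with $\tilde w_I(i)=\xi_1(x_i)\partial_iF_I$. By \eqref{forms}, the fields $w_I$, $\tilde w_I$ and $\nabla F_I$ have length $O_\prec(1)$, and their Jacobians have operator norm $O_\prec(N^{-1/2})$. Since $\|\Theta\|_2^2=d$, the Poincar\'e inequality gives $\E\|\Delta_1\|_2^2\prec k/N$.

The term $\Delta_0$ is too large for a direct estimate, so we integrate by parts once more. For a smooth bounded vector field $\psi$ on $\R^{d+M}$ with bounded derivatives, this yields
\begin{align}\label{stein}
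\E\big[\langle F,\psi(F)\rangle-\langle\mathcal C,\nabla\psi(F)\rangle\big]=\E\langle\Delta_1,\nabla\psi(F)\rangle+\E\langle\Delta_2,\nabla^2\psi(F)\rangle,
\end{align}
where $\Delta_2=\sum_i\xi_3(x_i)\,\theta_i\otimes\theta_i\otimes\partial_iF$. The part of $\Delta_2$ coming from the linear components of $F$ is $\sum_i\xi_3(x_i)\theta_i^{\otimes3}$. By \eqref{generic}, its expected squared norm is at most
\begin{align*}
C\Big\|\sum_i\theta_i^{\otimes3}\Big\|_2^2+C\sum_i|\theta_i|^6\prec k/N .
\end{align*}
For the other part, the identity $\sum_j\langle\theta_i,\theta_j\rangle^2=|\theta_i|^2$ gives
\begin{align*}
\Big\|\sum_iy_i\,\theta_i\otimes\theta_i\Big\|_2^2\le\max_i|\theta_i|^2\sum_iy_i^2
\end{align*}
for all real $y_i$. We use this with $y_i=\xi_3(x_i)\partial_iF_I$. Altogether $\E\|\Delta_2\|_2^2\prec k/N$.

Let $\pi$ be the density of $\hat F=F+r_1g$, and let $\varphi$ be a smooth vector field with compact support. Take $\psi=\E\varphi(\cdot+r_1g)$ in \eqref{stein}. By Gaussian integration by parts the left side equals
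\begin{align*}
\E\big[\langle\hat F,\varphi(\hat F)\rangle-\langle\mathcal C_1,\nabla\varphi(\hat F)\rangle\big]=\E\big\langle\varphi(\hat F),\ \hat F+\mathcal C_1\nabla\log\pi(\hat F)\big\rangle .
\end{align*}
By \eqref{bessel} and the Cauchy--Schwarz inequality, the right side of \eqref{stein} is at most $O_\prec(\sqrt{k/N})\,(\E|\varphi(\hat F)|^2)^{1/2}$. As $\varphi$ is arbitrary,
\begin{align*}
\E\big|\hat F+\mathcal C_1\nabla\log\pi(\hat F)\big|^2\prec k/N .
\end{align*}
We have $r_1^2\le\mathcal C_1\le CM$. So the Fisher information of $\pi$ relative to $\N(0,\mathcal C_1)$ is $O_\prec(k/N)$, and (a) gives \eqref{goal2}.
\QED

\section*{References}
\begingroup\small\parindent0pt\parskip3pt

Anderson, G.W., Guionnet, A. and Zeitouni, O. (2010). \emph{An Introduction to Random Matrices}. Cambridge University Press.

Bai, Z.D. and Yao, J. (2005). On the convergence of the spectral empirical process of Wigner matrices. \emph{Bernoulli} 11.

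Bardet, J.-B., Gozlan, N., Malrieu, F. and Zitt, P.-A. (2018). Functional inequalities for Gaussian convolutions of compactly supported measures: explicit bounds and dimension dependence. \emph{Bernoulli} 24.

Benigni, L. and Lopatto, P. (2026). Quantitative eigenvector universality for generalized Wigner matrices. arXiv:2606.06419.

Bloemendal, A. and Vir\'ag, B. (2016). Limits of spiked random matrices II. \emph{Ann. Probab.} 44.

Bobkov, S.G. and Ledoux, M. (2000). From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. \emph{Geom. Funct. Anal.} 10.

Bourgade, P. and Yau, H.-T. (2017). The eigenvector moment flow and local quantum unique ergodicity. \emph{Comm. Math. Phys.} 350.

Bubeck, S. and Ganguly, S. (2018). Entropic CLT and phase transition in high-dimensional Wishart matrices. \emph{Int. Math. Res. Not.} 2018.

Dette, H. and Nagel, J. (2012). Distributions on unbounded moment spaces and random moment sequences. \emph{Ann. Probab.} 40.

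Ding, X. and Trogdon, T. (2021). A Riemann--Hilbert approach to the perturbation theory for orthogonal polynomials: applications to numerical linear algebra and random matrix theory. arXiv:2112.12354.

Dumitriu, I. and Edelman, A. (2002). Matrix models for beta ensembles. \emph{J. Math. Phys.} 43.

Erd\H{o}s, L., Knowles, A., Yau, H.-T. and Yin, J. (2013). The local semicircle law for a general class of random matrices. \emph{Electron. J. Probab.} 18.

Erd\H{o}s, L. and Kolupaiev, O. (2026). Beyond normal fluctuations in local laws for Wigner matrices. arXiv:2609.03924.

Erd\H{o}s, L., Schlein, B. and Yau, H.-T. (2011). Universality of random matrices and local relaxation flow. \emph{Invent. Math.} 185.

Fathi, M. (2021). Higher-order Stein kernels for Gaussian approximation. \emph{Studia Math.} 256.

Gamboa, F., Nagel, J. and Rouault, A. (2016). Sum rules via large deviations. \emph{J. Funct. Anal.} 270.

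Gamboa, F. and Rouault, A. (2011). Large deviations for random spectral measures and sum rules. \emph{Appl. Math. Res. Express} 2011.

Grunewald, N., Otto, F., Villani, C. and Westdickenberg, M.G. (2009). A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45.

Knowles, A. and Yin, J. (2013). Eigenvector distribution of Wigner matrices. \emph{Probab. Theory Related Fields} 155.

Krishnapur, M., Rider, B. and Vir\'ag, B. (2016). Universality of the stochastic Airy operator. \emph{Comm. Pure Appl. Math.} 69.

Kwak, H.-G. (2026). Operator limits of random matrices: edge universality and sharp approximations. arXiv:2610.35808.

Nagel, J. (2013). Moderate deviations for spectral measures of random matrix ensembles. arXiv:1308.5516.

O'Rourke, S., Renfrew, D. and Soshnikov, A. (2013). On fluctuations of matrix entries of regular functions of Wigner matrices with non-identically distributed entries. \emph{J. Theoret. Probab.} 26.

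Paquette, E. and Trogdon, T. (2023). Universality for the conjugate gradient and MINRES algorithms on sample covariance matrices. \emph{Comm. Pure Appl. Math.} 76.

Pfrang, C.W., Deift, P. and Menon, G. (2014). How long does it take to compute the eigenvalues of a random symmetric matrix? \emph{MSRI Publications} 65.

Pizzo, A., Renfrew, D. and Soshnikov, A. (2012). Fluctuations of matrix entries of regular functions of Wigner matrices. \emph{J. Stat. Phys.} 146.

Ram\'irez, J., Rider, B. and Vir\'ag, B. (2011). Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24.

Tao, T. and Vu, V. (2011). Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} 206.

Trotter, H.F. (1984). Eigenvalue distributions of large Hermitian matrices; Wigner's semi-circle law and a theorem of Kac, Murdock, and Szeg\H{o}. \emph{Adv. Math.} 54.

\endgroup
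\end{document}
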